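\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cV{\mathcal{V}}
\def\cC{\mathcal{C}}
\def\fe{\mathfrak{e}}
\def\dd{\,\mathrm{d}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Limit shapes and Gaussian free field fluctuations\\ for ordered random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $d$ independent random walks conditioned to stay ordered, over a number of steps proportional to $d$. The increments have any density $e^{-V}$ with $V''$ continuous and bounded between two positive constants, so no determinantal formula is available. For the Doob $h$-transform and for bridges, with arbitrary boundary profiles, we prove that the walks have a deterministic limit shape and that their linear statistics converge to a Gaussian free field. The covariance is the inverse of the second variation of a surface tension functional. It degenerates at the free boundary of the limit shape and, unlike for Dyson Brownian motion, its coupling constant varies with the density of particles.
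\end{abstract}

\section{Introduction}

Random walks that never change their order form a random surface. For nearest-neighbour walks and Brownian motions this surface is determinantal, and is closely related to random tilings and random matrices. When the number $d$ of walks is comparable with the number $n$ of steps, one expects a deterministic limit shape with a free boundary, the arctic curve, and Gaussian free field fluctuations inside it. This picture is due to Kenyon and Okounkov \cite{KO} and has been confirmed in many solvable cases, for example \cite{BF,Duits,Huang}.

Much less is known for other increments. The conditioned process was constructed for fixed $d$ in \cite{DW,EK}. Denisov and FitzGerald \cite{DF} solved the case of exponential increments and pointed to the regime of growing $d$ as one which calls for better control of the harmonic function. Denisov, FitzGerald and Wachtel \cite{DFW} obtained such control for continuous-time walks with log-concave increments. They showed that the law of large numbers and the fluctuations of linear statistics are those of Dyson Brownian motion when $d=n^a$ with $a<1/16$, and that the edge converges to the Airy line ensemble when $a<3/50$. When $d$ is proportional to $n$, the distance between neighbouring walks is of the size of one step and there is no Brownian approximation.

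In this paper we find the limit shape and the global fluctuations in the proportional regime. Let $S(n)=(S_1(n),\ldots,S_d(n))$ be a random walk whose components have independent increments with mean zero and density $e^{-V}$, where for some $\kappa>0$
\begin{equation}\label{ass}
V\in C^2(\R),\qquad \kappa\le V''\le\kappa^{-1}.
\end{equation}
We assume neither symmetry nor closeness to a solvable case. The walk starts from $x^0\in W^d=\{x_1\le\cdots\le x_d\}$ and $\tau$ is its exit time from $W^d$. Let $h$ be the positive harmonic function for the killed walk from \cite{DW,EK}, see Appendix \ref{app}. We write $Z$ for either of the following processes.
\begin{itemize}
\item The \emph{Doob $h$-transform} of the killed walk. In this case put $T=\infty$.
\item The \emph{bridge}, which is $S$ conditioned on $\tau>n$ and $S(n)=x^1\in W^d$, where $n=\lfloor Td\rfloor$ and $0<T<\infty$.
\end{itemize}
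We assume that $y\mapsto x^0_{\lceil dy\rceil}/d$ converges in $L^2(0,1)$ to a function $u_0$ as $d\to\infty$, and for bridges that $x^1$ converges in the same sense to $u_T$. The walks may therefore all start from zero, or start in several separated groups.

The results are stated in terms of a surface tension. For a velocity $s\in\R$ and a spacing $r>0$, consider arrays $(\phi_x)_{x\in\Z^2}$ with $\phi_0=0$, $\phi_{x+Le_1}=\phi_x+sL$ and $\phi_{x+Le_2}=\phi_x+rL$. Put $p=(s,r)$ and
\begin{equation}\label{sigmaL}
\sigma_L(p)=-\frac1{L^2}\log\int\prod_{x\in\{0,\ldots,L-1\}^2}e^{-V(\phi_{x+e_1}-\phi_x)}1_{\{\phi_x\le\phi_{x+e_2}\}}\dd\phi .
\end{equation}

\begin{proposition}\label{tension}
As $L\to\infty$, $\sigma_L-\sigma_L(0,1)$ converges in $C^2_{\rm loc}(\R\times(0,\infty))$ to a function $\sigma$. Write $M=\partial_s\sigma$, $P=-\partial_r\sigma$ and $a(p)[q]=q\cdot D^2\sigma(p)q$. Then $|M|\le C(1+|s|)$ and $0<rP\le1$. Uniformly in $s$, we have $rP\to1$ as $r\to0$, and $P$ is bounded away from zero when $r$ is bounded. Moreover
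\begin{equation}\label{abounds}
\max(\kappa q_1^2,\,cP^2q_2^2)\le a(p)[q]\le\kappa^{-1}q_1^2+Cr^{-2}q_2^2 .
\end{equation}
\end{proposition}

We call $M$ the momentum and $P$ the pressure. Let $\Omega=(0,T)\times(0,1)$, with coordinates $t$ for time and $y$ for the label of a walk. A \emph{profile} is a function $u$ on $\Omega$ which is non-decreasing in $y$ and lies in $H^1((0,T');L^2(0,1))$ for all finite $T'\le T$. Put $s=\partial_tu$, let $r$ be the density of the absolutely continuous part of the Stieltjes measure $u(t,\mathrm dy)$, and write $\nabla u=(s,r)$. A profile is a \emph{solution} if $r>0$ almost everywhere and the following hold, with $M$ and $P$ evaluated at $\nabla u$.
\begin{enumerate}[(S1)]
\item $P\in L^2_{\rm loc}((0,T);H^1_0(0,1))$ and $\partial_tM=\partial_yP$.
\item For almost every $t$, $P(t,\cdot)$ vanishes on the singular part of $u(t,\mathrm dy)$.
\item $u(0,\cdot)=u_0$. If $T<\infty$ then $u(T,\cdot)=u_T$, and otherwise $\|u(t,\cdot)\|_2=o(t)$ as $t\to\infty$.
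\end{enumerate}
These are the Euler--Lagrange equations for $\int\sigma(\nabla u)$. The density of particles is $1/r$, and it tends to zero where $P$ does. This happens at the outer edges $y=0,1$ and at the edges of any empty region, which corresponds to a jump of $u$.

\begin{theorem}\label{shape}
There is exactly one solution $u$. Its spacing $r$ is bounded away from zero for $t$ in compact subsets of $(0,T)$. For every $t\in(0,T)$,
\[
\int_0^1\E\big|d^{-1}Z_{\lceil dy\rceil}(\lfloor dt\rfloor)-u(t,y)\big|^2\dd y\to0,\qquad d\to\infty.
\]
\end{theorem}

Our main result describes the fluctuations. For $\psi\in\cC=C_c^\infty((0,T)\times[0,1])$ let
\[
\cE(\psi)=\int_\Omega\nabla\psi\cdot D^2\sigma(\nabla u)\nabla\psi\dd t\dd y .
\]

\begin{theorem}\label{gff}
Let $t_1,\ldots,t_m\in(0,T)$ and define $F_d$ and $\Lambda$ in one of the following ways.
\begin{enumerate}[(i)]
\item For $f_1,\ldots,f_m\in C[0,1]$,
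\[
F_d=\frac1d\sum_{j=1}^m\sum_{i=1}^df_j\Big(\frac id\Big)Z_i(\lfloor dt_j\rfloor),\qquad\Lambda(\psi)=\sum_{j=1}^m\int_0^1f_j(y)\psi(t_j,y)\dd y.
\]
\item For $f_1,\ldots,f_m\in C^1(\R)$ with bounded derivatives,
\[
F_d=\sum_{j=1}^m\sum_{i=1}^df_j\Big(\frac{Z_i(\lfloor dt_j\rfloor)}d\Big),\qquad\Lambda(\psi)=\sum_{j=1}^m\int_0^1f_j'(u(t_j,y))\psi(t_j,y)\dd y.
\]
\end{enumerate}
Then, as $d\to\infty$,
\[
\Var F_d\to\cV:=\sup_{\psi\in\cC}\{2\Lambda(\psi)-\cE(\psi)\}<\infty,
\]
and $F_d-\E F_d$ converges in distribution to $N(0,\cV)$.
\end{theorem}

The statement is linear in the $f_j$, so it gives joint convergence. The limit is the Gaussian free field with energy $\cE$, that is, with covariance $(-\operatorname{div}D^2\sigma(\nabla u)\nabla)^{-1}$. The form of this answer is universal, but the field is not the one from random matrix theory. In terms of the particle counting function its coupling constant is $r^2(\det D^2\sigma)^{1/2}$. For non-intersecting Brownian motions $\sigma=s^2/2+\pi^2/(6r^2)$ and this quantity is identically $\pi$. Here, by \eqref{abounds}, it is positive and at most $Cr$, so it cannot be constant. Free fields with a varying coupling constant have been predicted in the physics literature for interacting one-dimensional systems \cite{BD,GBDJ}. Note that \eqref{ass} excludes the exponential increments of \cite{DF}, and that we do not treat the regime $d=o(n)$.

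Ordered walks are a gradient interface with a hard constraint in one direction, see \cite{Sheffield} for the general theory. For smooth uniformly convex interactions, free field limits around a plane were proved in \cite{GOS,Miller,NS}, and the covariance was identified with the Hessian of the surface tension in \cite{AW}. Hydrodynamic limits for some degenerate potentials are obtained in \cite{Dario}. Free field limits with hard constraints are known for weakly interacting dimers \cite{GMT} and, in the recent preprint \cite{OpenAI}, for uniform real Lipschitz functions on the triangular lattice. These fluctuation results concern macroscopically flat surfaces. In Theorem \ref{gff} the slope varies and is unbounded, the limit shape may be discontinuous, and $\cE$ degenerates on a free boundary whose regularity is unknown.

The proof uses no formula for $h$. Following Naddaf and Spencer \cite{NS}, we homogenise the Helffer--Sj\"ostrand formula \cite{HS} for the variance. The ordering makes the coefficient between neighbouring walks infinite when they touch and zero otherwise. We handle this by using cut-offs which depend on the \emph{position} of a walk and not on its label. They respect the ordering, and they give exact identities, akin to the loop equations of \cite{Johansson}, which replace the missing ellipticity. The free boundary is handled by observing that the spacing $r$ is a positive supersolution of the linearised equation. Moser's logarithmic estimate \cite{Moser} then shows that the set where $r$ is infinite has zero capacity. We also use the coupling of Langevin dynamics from \cite{FS}, truncated test functions as in \cite{BM}, two-scale limits as in \cite{Zhikov} and Stein's method in the spirit of \cite{LLW}.

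Section \ref{sec:finite} collects estimates in finite volume. Proposition \ref{tension} is proved in Section \ref{sec:tension}, Theorem \ref{shape} in Section \ref{sec:shape} and Theorem \ref{gff} in Section \ref{sec:fluct}. Appendix \ref{app} contains the two facts that we need about the Doob $h$-transform.

\section{Finite systems and uniform bounds}\label{sec:finite}

Sites are written $x=(k,i)\in\Z^2$, where $k$ is time and $i$ is the label. For an array $v$ put $\nabla v_x=v_{x+e_1}-v_x$. The increments and gaps of an array of heights $\phi$ are
\[
\eta_x=\nabla\phi_x,\qquad g_x=\phi_{x+e_2}-\phi_x.
\]
A \emph{system} is a random array with density proportional to $e^{-H}$, $H=\sum_xV(\eta_x)$, on the polyhedron where all gaps are non-negative, in one of three settings.
\begin{enumerate}[(a)]
\item \emph{Walks.} The sites are $\{0,\ldots,n\}\times\{1,\ldots,d\}$. The heights are fixed at time $0$, and are either fixed or free at time $n$.
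\item \emph{Box.} The free sites form a rectangle. The neighbouring heights are fixed, with the top row strictly above the bottom row.
\item \emph{Torus.} The arrays are those in \eqref{sigmaL}, regarded modulo constants. The law is denoted by $\nu_{L,p}$.
\end{enumerate}
Sums run over the terms which involve a free site. We write $\partial_x=\partial/\partial\phi_x$ for free $x$, and $D=(\partial_x)$.

Let $P_x$ be the density of $g_x$ at zero. For walks put $P_{(k,0)}=P_{(k,d)}=0$. Integrating $\partial_xe^{-H}$ over the polyhedron gives, for $0<k<n$,
\begin{equation}\label{balance}
\E V'(\eta_x)-\E V'(\eta_{x-e_1})=P_x-P_{x-e_2}.
\end{equation}

\subsection{A variational formula for the variance}

Let $H^1$ be the Sobolev space with respect to the law of the system. Consider fields $v=(v_x(\phi))$ in $H^1$ which vanish at fixed sites, and on the torus are periodic in $x$. Such a field is \emph{tangent} if $v_x=v_{x+e_2}$ on each face $\{g_x=0\}$, in the sense of traces. Tangency is preserved by the truncation $[v_x]_K=\max(-K,\min(v_x,K))$, and by multiplying $v_x$ by a bounded Lipschitz function of $(k,\phi_x)$. Define
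\[
\delta v=\sum_x\big(V'(\eta_x)\nabla v_x-\partial_xv_x\big),\qquad
Q_x(v)=\E\Big[\sum_{x'}(\partial_{x'}v_x)^2+V''(\eta_x)(\nabla v_x)^2\Big].
\]
Put $Q=\sum_xQ_x$ and let $Q(\cdot,\cdot)$ be the associated bilinear form.

\begin{lemma}\label{HS}
For tangent $v$ and $F\in H^1$ we have $\E[F\delta v]=\E\langle DF,v\rangle$ and $\E(\delta v)^2\le Q(v)$. Moreover
\begin{equation}\label{varf}
\Var F=\max_{v\ \rm tangent}\{2\E\langle DF,v\rangle-Q(v)\}.
\end{equation}
\end{lemma}

\begin{proof}
The polyhedron is a product of Weyl chambers or alcoves, one for each time. It is therefore a fundamental domain for the group generated by reflections in its faces. A field in $H^1$ is tangent exactly when its equivariant extension is locally $H^1$. Cutting off at infinity and convolving the extension with a radial kernel shows that smooth compactly supported tangent fields are dense. For these the first identity is the divergence theorem. If $v,v'$ are two of them, then $(Dv)v'$ is tangent because the faces are flat, and
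\[
\langle D\delta v,v'\rangle=\delta((Dv)v')+\tr(Dv\,Dv')+\sum_xV''(\eta_x)\nabla v_x\nabla v'_x.
\]
Hence $\E[\delta v\,\delta v']$ is the expectation of the last two terms. So $\E(\delta v)^2\le Q(v)$, and $\E[\delta v\,\delta v']=Q(v,v')$ if $Dv$ is symmetric. These formulae extend by density. Since $\Var F\ge2\E[F\delta v]-\E(\delta v)^2$, we obtain one inequality in \eqref{varf}.

A log-concave probability measure satisfies a Poincar\'e inequality \cite{Bobkov}, so there is $f\in H^1$ with $\E\langle Df,Df'\rangle=\Cov(F,f')$ for all $f'\in H^1$. The even extension of $f$ solves an elliptic equation with locally Lipschitz coefficients, and so is locally $H^2$. Thus $v=Df$ is equivariant and locally $H^1$, $Dv$ is symmetric and $\delta v=F-\E F$. It follows that $Q(v,v')=\E\langle DF,v'\rangle$ for compactly supported tangent $v'$. For a scalar cut-off $\chi$ this gives
\[
Q(\chi v)=\E[\chi^2\langle DF,v\rangle]+\E[|D\chi|^2|v|^2].
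\]
Letting $\chi\uparrow1$ shows that $v$ is tangent and $Q(v)=\E\langle DF,v\rangle=\Var F$.
\end{proof}

A form of the Brascamp--Lieb inequality \cite{BL} follows at once:
\begin{equation}\label{BL}
\text{if }\langle DF,v\rangle=\sum_xJ_x\nabla v_x\text{ for all }v,\text{ then }\Var F\le\kappa^{-1}\sum_x\E J_x^2.
\end{equation}
In particular $\Var\eta_x\le1/\kappa$, and $\Var\phi_{(k,i)}\le k/\kappa$ for walks. An affine function $Y$ of $\phi$ has a log-concave law, so $\E Y^4\le C(\E|Y|)^4$ by Borell's lemma. Put $\gamma_x=1-\Cov(\eta_x,V'(\eta_x))$. Compare $\eta_x$ with the average of $\eta_{x+e_2},\ldots,\eta_{x+je_2}$, whose variance is at most $1/(\kappa j)$. This gives
\begin{equation}\label{smallgap}
0\le1-\gamma_x\le\frac{\Var\eta_x}\kappa\le\frac Cj+C\Big(\sum_{l=0}^{j-1}\E[g_{x+le_2}+g_{x+e_1+le_2}]\Big)^2.
\end{equation}

The form $Q$ contains no differences in the label direction, but tangency gives some control of them. Let $\cK_x(K)=\{g_x\le K,\ |\eta_x-\eta_{x-e_1}|\le K\}$.

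\begin{lemma}\label{hardy}
If $v$ is tangent and $x$ is a free site with four neighbours, then
\[
\E\big[g_x^{-2}(v_{x+e_2}-v_x)^2;\cK_x(K)\big]\le C_K\big(Q_x(v)+Q_{x+e_2}(v)\big).
\]
\end{lemma}

\begin{proof}
Condition on all heights except $\phi_x$, and consider the interval of its allowed values on which $g_x\le K$. If this interval meets $\cK_x(K)$, then $|\eta_x-\eta_{x-e_1}|\le3K$ throughout it. The conditional density then varies on it by a factor of at most $e^{3K^2/\kappa}$. The function $f=v_{x+e_2}-v_x$ vanishes at the endpoint $g_x=0$, so Hardy's inequality $\int f^2/g_x^2\le4\int(\partial_xf)^2$ applies.
\end{proof}

\subsection{Coupling two systems}

\begin{lemma}\label{coupling}
Let $\phi,\phi'$ be systems of type (a) or (c). Let $R$ be a finite set of sites which is free in both and is involved in the same increments and gaps in both. A torus is normalised by fixing one height outside $R$. Let $\zeta\ge0$ vanish off $R$ and let $\Gamma$ be non-decreasing and Lipschitz. There is a coupling under which $w=\phi-\phi'$ satisfies
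\[
\sum_x\E\big[(V'(\eta_x)-V'(\eta'_x))\nabla(\zeta\Gamma(w))_x\big]\le\|\Gamma\|_\infty\sum_x|\zeta_{x+e_2}-\zeta_x|(P_x+P'_x).
\]
If $\zeta$ is constant across every gap, the right-hand side is zero also for unbounded $\Gamma$.
\end{lemma}

\begin{proof}
Replace each constraint by the convex potential $W(g)=\lambda(g_-)^2/2$. As $\lambda\to\infty$ the laws and their moments converge. The density of $g_x$ is $e^{-W}$ times a log-concave function which converges uniformly near zero, so $\E|W'(g_x)|\to P_x$.

Run stationary Langevin dynamics for the two penalised systems, with the same Brownian motions on $R$. Then $w_x$ is differentiable in time for $x\in R$. If $\hat\Gamma'=\Gamma$, the time derivative of $-\sum_x\zeta_x\hat\Gamma(w_x)$ is
\[
\sum_x(V'(\eta_x)-V'(\eta'_x))\nabla(\zeta\Gamma(w))_x+\sum_x(W'(g_x)-W'(g'_x))\big(\zeta_{x+e_2}\Gamma(w_{x+e_2})-\zeta_x\Gamma(w_x)\big).
\]
By monotonicity of $W'$ and $\Gamma$, each term of the second sum is at least
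\[
-\|\Gamma\|_\infty|\zeta_{x+e_2}-\zeta_x|\big(|W'(g_x)|+|W'(g'_x)|\big).
\]
The expectation of $\sum_x\zeta_x\hat\Gamma(w_x)$ is bounded in time. Average the joint law over a long time interval and take weak limits, first in the length of the interval and then in $\lambda$. Tightness and uniform integrability follow from the marginals.
\end{proof}

\section{The surface tension}\label{sec:tension}

Given $p=(s,r)$ and $q\in\R^2$, define $\alpha,\beta$ by $q=(\alpha+\beta s,\beta r)$. For a box or torus $B$ put
\[
v^q_x=\alpha k+\beta\phi_x,\qquad S^q_B=\sum_xV'(\eta_x)(\alpha+\beta\eta_x),
\]
the sum being over increments that involve $B$. We use $v^q$ only through its differences and its derivatives $\partial_{x'}v^q_x=\beta1_{\{x=x'\}}$. It satisfies the condition on the faces, so Lemma \ref{hardy} also holds for $v^q$ plus a tangent field. For tangent $v$, the identity $\E\delta v=0$ gives $\E\langle DS_B^q,v\rangle=Q(v^q,v)$. Hence \eqref{varf} becomes
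\begin{equation}\label{cell}
Q(v^q)-\Var S^q_B=\min_{v\ \rm tangent}Q(v^q+v).
\end{equation}
The substitution $\phi_x=sk+r\tilde\phi_x$ makes the domain in \eqref{sigmaL} independent of $p$. Differentiating then gives, under $\nu_{L,p}$,
\begin{equation}\label{derivs}
\partial_s\sigma_L=\E V'(\eta_0),\quad-\partial_r\sigma_L=\frac{\gamma_0-L^{-2}}r,\quad q\cdot D^2\sigma_Lq=\frac{Q(v^q)-\Var S^q_B-\beta^2}{L^2}.
\end{equation}
Differentiating without the substitution gives $-\partial_r\sigma_L=P_0$. Thus $P_0\le1/r$. Also $P_0$ is the mean of the conditional density of $\phi_0$ at its upper endpoint, given the other heights. This density is at least $c_K$ on $\cK_0(K)\cap\{g_{-e_2}\le K\}$, which has probability at least $1/2$ when $K\ge C(1+r)$. So $P_0$ is bounded away from zero for bounded $r$, uniformly in $s$ and $L$.

\subsection{Stationary states}

We regard arrays on $\Z^2$ modulo constants, with shifts $\theta_x$ and the topology of local convergence. A \emph{test function} is a compactly supported $C^1$ function of the increments in a rectangle and of the gaps in one of its interior columns. These variables determine all height differences in the rectangle.

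Let $A$ be a test function and $F=\sum_{x\in X}A\circ\theta_x$, where $X$ lies in one period of the torus. The derivative of $A\circ\theta_x$ along $v$ is a bounded combination of finitely many terms $\nabla v_{x'}$ and $(v_{x'+e_2}-v_{x'})1_{\cK_{x'}(K)}$. By \eqref{varf} and Lemma \ref{hardy}, uniformly in $p$ and large $L$,
\begin{equation}\label{poinc}
\Var\Phi(F)\le C_A|X|\,\E\Phi'(F)^2,\qquad\Phi\in C^1(\R).
\end{equation}

Under $\nu_{L,p}$ the increments and gaps have means $s$ and $r$ and bounded fourth moments. Let $\mu_p$ be a limit point as $L\to\infty$. It is stationary and satisfies \eqref{poinc}, so it is ergodic under each of $\theta_{e_1}$ and $\theta_{e_2}$. A gap has a log-concave law with mean $r$, so it is almost surely positive. The law of a box depends continuously on its boundary data, so under $\mu_p$ the conditional law in a rectangle is a system of type (b). In particular small gaps have positive probability, and by ergodicity
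\begin{equation}\label{touch}
\inf_kg_{(k,i)}=0\quad\text{almost surely, for every }i.
\end{equation}

Below, $R$ denotes a square of interior sites with side $\ell$, $R'$ is the concentric square with side $\ell/2$, and $\av_R$ is the average over $x\in R$.

\begin{lemma}\label{rigid}
Consider a sequence of systems of type (a) or (c), and squares $R$ with $\ell\to\infty$. Suppose that
\begin{enumerate}[(i)]
\item for some constants $c_R$ and for $x$ uniform in $R$, $(\phi_x-p\cdot x-c_R)/\ell\to0$ in probability;
\item $\av_R(\E|\eta_x|+P_x)$ is bounded and $\limsup\av_{R'}\E g_x\le r$.
\end{enumerate}
Then the law of $\theta_x\phi$, with $x$ uniform in $R'$, converges to $\mu_p$. In particular $\nu_{L,p_L}\to\mu_p$ whenever $p_L\to p$.
\end{lemma}

\begin{proof}
The tori $\nu_{L,p_L}$, normalised at a site next to $R$, satisfy the hypotheses when $\ell\le L/3$. Indeed, $\phi_x$ is a sum of $O(\ell)$ increments and gaps. Each is approximated in $L^1$ by test functions, uniformly in $L$, so \eqref{poinc} gives (i). The last assertion therefore follows from the first.

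Let $\phi'$ be such tori along a sequence which converges to $\mu_p$, shifted to have the same constants $c_R$. Apply Lemma \ref{coupling} with $\Gamma(w)=[w]_{\eps\ell}$, and with $\zeta$ equal to one on $R'$ and with differences $O(1/\ell)$. By (ii),
\[
\kappa\av_{R'}\E(\nabla\Gamma(w)_x)^2\le C\eps.
\]
By (i), $\nabla\Gamma(w)_x=\eta_x-\eta'_x$ with probability tending to one. Let $\eps\to0$ slowly and take a limit point of the joint law seen from a uniform site of $R'$. In the limit $\eta=\eta'$, so $g-g'$ is constant along each row. This constant is non-negative by \eqref{touch}, and has non-positive mean by (ii) and Fatou's lemma. Hence $g=g'$.
\end{proof}

It follows from \eqref{derivs} that $D\sigma_L$ converges locally uniformly to $(M,-P)$, where
\begin{equation}\label{MP}
M(p)=\mu_p[V'(\eta_0)],\qquad rP(p)=1-\Cov_{\mu_p}(\eta_0,V'(\eta_0)).
\end{equation}
The statements about $M$ and $P$ in Proposition \ref{tension} follow from \eqref{smallgap} and the bounds on $P_0$ above.

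\subsection{A lower bound for the energy}

For $B=\{1,\ldots,\ell-1\}^2$ define
\begin{equation}\label{aell}
a_\ell(p)[q]=\mu_p\big[\beta^2+V''(\eta_0)(\alpha+\beta\eta_0)^2\big]-\ell^{-2}\mu_p\big[\Var(S^q_B\mid\phi\text{ off }B)\big].
\end{equation}

\begin{lemma}\label{energy}
Consider a sequence of systems, squares $R$ with sides tending to infinity, and fields $v$ which are tangent, or on a torus differ from a tangent field by some $v^{q'}$. Suppose that for $x$ uniform in $R$ the law of $\theta_x\phi$ converges to $\mu_p$ and $\eta_x^2$ is uniformly integrable. Suppose also that
\[
\av_RQ_x(v)\to m,\quad\av_R\E\nabla v_x\to q_1,\quad\av_R\E[\partial_xv_x-V'(\eta_x)\nabla v_x]\to P(p)q_2-M(p)q_1.
\]
Then $\limsup_{\ell\to\infty}a_\ell(p)[q]\le m$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_p$. We may discard from the averages a boundary layer of $R$ whose width grows slowly. This does not increase $m$ or change the other limits.

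\emph{Step 1: weak limits.} By the Cauchy--Schwarz inequality and the Riesz representation theorem, along a subsequence there are $\omega_{x'},b_1\in L^2(\mu)$ such that
\[
\av_R\E[\partial_{x+x'}v_x\,A\circ\theta_x]\to\mu[\omega_{x'}A],\qquad\av_R\E[\nabla v_x\,A\circ\theta_x]\to\mu[b_1A]
\]
for all bounded continuous local $A$. Lower semicontinuity and uniform integrability give
\begin{equation}\label{limits}
\mu\Big[\sum_{x'}\omega_{x'}^2+V''(\eta_0)b_1^2\Big]\le m,\quad\mu[b_1]=q_1,\quad\mu[\omega_0-V'(\eta_0)b_1]=Pq_2-Mq_1.
\end{equation}
In the same way, by Lemma \ref{hardy}, $v_{x+e_2}-v_x$ has a weak limit $b_2$ against functions supported in one of the events $\cK_0(K)$. On each of these events $b_2/g_0$ is square integrable. Summing differences around a unit square gives $b_2\circ\theta_{e_1}-b_2=b_1\circ\theta_{e_2}-b_1$.

\emph{Step 2: a potential.} Fix a test function $A\ge0$ supported in some $\cK_0(K)$ with $\mu[A]>0$. Let $N$ be the first $j\ge0$ for which $\cK_{je_1}(K)$ occurs. A Poincar\'e inequality with constant $\lambda^2$ implies exponential concentration on the scale $\lambda$ \cite[Section 3.1]{Ledoux}. So \eqref{poinc} gives $\mu(N\ge j)\le Ce^{-c\sqrt j}$. Since
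\[
|b_2|\le\sum_{j\ge0}1_{\{N\ge j\}}\big(|b_2|1_{\cK_0(K)}+|b_1|+|b_1\circ\theta_{e_2}|\big)\circ\theta_{je_1},
\]
the Cauchy--Schwarz inequality shows that $b_2\in L^1(\mu)$. Define $U$ by $U_0=0$ and $U_{x+e_j}-U_x=b_j\circ\theta_x$. Let $\tilde q=(\mu[b_1],\mu[b_2])$, with corresponding $\alpha,\beta$, and normalise $\phi_0=0$. By the ergodic theorem in each direction, $\phi_x-p\cdot x$ and $\hat U_x=U_x-v^{\tilde q}_x$ are $o(|x|)$ in $L^1(\mu)$.

Let $B=\ell e_1+\{1,\ldots,\ell-1\}^2$. Integration by parts against a test function supported where the gaps are positive is a linear identity in $v$, so it passes to the weak limit. It shows that, given almost any configuration off $B$, the weak derivatives of $U_x$ in the interior of the polyhedron are
\[
\partial_{x'}U_x=\omega_{x'-x}\circ\theta_x-\omega_{x'},\qquad x'\in B.
\]
The polyhedron is bounded and convex, and the conditional density is bounded above and below on it. Thus $U_x\in H^1$. Since $(U_{x+e_2}-U_x)/g_x$ is square integrable there, $U_{x+e_2}-U_x$ has zero trace on $\{g_x=0\}$.

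\emph{Step 3: a cut-off in position.} Let $0\le\zeta\le1$ be smooth with compact support in the parallelogram $\{(t,st+ry):1<t<2,\ 0<y<1\}$, and put $\zeta_x=\zeta(k/\ell,\phi_x/\ell)$. Let $E$ be the event that $\zeta_x=0$ on the rows just above and below $B$. It depends only on the heights off $B$, and $\mu(E)\to1$ by the pointwise ergodic theorem along these two rows. The field
\[
\tilde v_x=1_E\,\zeta_x[\hat U_x]_{\eps\ell},\qquad x\in B,
\]
is tangent for the conditional system in $B$. By the chain rule,
\begin{align*}
\partial_{x'}\tilde v_x&=\lambda_x\big(\omega_{x'-x}\circ\theta_x-\beta1_{\{x=x'\}}-\omega_{x'}\big)+O(\eps)1_{\{x=x'\}},\\
\nabla\tilde v_x&=\lambda'_x\big(b_1\circ\theta_x-\alpha-\beta\eta_x\big)+O(\eps)(1+|\eta_x|),
\end{align*}
with constants depending on $\zeta$. Here $\lambda_x,\lambda'_x\in[0,1]$. Both equal one if $E$ occurs, $\zeta_x=\zeta_{x+e_1}=1$ and $|\hat U_x|,|\hat U_{x+e_1}|<\eps\ell$.

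Let $\ell\to\infty$, then $\eps\to0$, and then let $\{\zeta=1\}$ exhaust the parallelogram. For uniform $x\in B$, the probability that $\lambda_x=\lambda_x'=1$ tends to one. Also $\sum_{x'\in B}\mu[\omega_{x'}^2]\to0$, because $B$ moves off to infinity. By stationarity, the vector $(\partial_{x'}(v^{\tilde q}+\tilde v)_x)_{x'\in B}$ and the difference $\nabla(v^{\tilde q}+\tilde v)_x$ can therefore be replaced by $(\omega_{x'-x}\circ\theta_x)_{x'\in B}$ and $b_1\circ\theta_x$, with a mean square error whose average over $x$ tends to zero.

Now \eqref{cell} for the conditional system and \eqref{limits} give $\limsup_\ell a_\ell(p)[\tilde q]\le m$. The same replacement in $\ell^{-2}\mu[\delta\tilde v]=0$ gives
\[
\mu[\omega_0-V'(\eta_0)b_1]=\beta-\mu[V'(\eta_0)(\alpha+\beta\eta_0)]=P\tilde q_2-M\tilde q_1.
\]
As $P>0$, comparison with \eqref{limits} shows that $\tilde q=q$.
\end{proof}

\subsection{Proof of Proposition \ref{tension}}

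Let $p_L\to p$ and let $v$ be $v^q$ plus the minimiser in \eqref{cell} on the torus. A tangent field contributes nothing to $\sum_x\E\nabla v_x$ or to $\E\delta v$. So, along subsequences, Lemma \ref{energy} applies with this $q$, and \eqref{derivs} gives
\[
\limsup_\ell a_\ell(p)[q]\le\liminf_Lq\cdot D^2\sigma_L(p_L)q.
\]
Conversely, the torus contains $\lfloor L/\ell\rfloor^2$ translates of $\{1,\ldots,\ell-1\}^2$ which are independent given the remaining heights. The variance in \eqref{derivs} is at least the sum of the expected conditional variances in these boxes. By Fatou's lemma, $\limsup_Lq\cdot D^2\sigma_L(p_L)q\le a_\ell(p)[q]$ for every $\ell$. Hence the Hessians converge locally uniformly, and
\begin{equation}\label{alim}
a(p)[q]=\lim_{\ell\to\infty}a_\ell(p)[q].
\end{equation}
The upper bound in \eqref{abounds} follows from \eqref{aell}, as $\alpha+\beta\eta_0=q_1+\beta(\eta_0-s)$. For the lower bound, apply the Cauchy--Schwarz inequality to the averages of $\E\nabla v_x$ and of $\E[\partial_xv_x-(V'(\eta_x)-\E V'(\eta_x))\nabla v_x]$, which converge to $q_1$ and $Pq_2$. \qed

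\section{The limit shape}\label{sec:shape}

From now on $I$ is a compact subinterval of $(0,T)$ and $\Omega_I=I\times(0,1)$. Constants may depend on $I$ and on the boundary data.

\subsection{Properties of solutions}

\begin{lemma}\label{pde}
There is at most one solution. A solution satisfies $r\ge c>0$ on $\Omega_I$. There are also $\chi_j\in H^1(\Omega_I)$ with values in $[0,1]$ and constants $c_j>0$ such that $\chi_j=0$ on $\{P<c_j\}$, $\chi_j\to1$ almost everywhere, and $\int_{\Omega_I}a(\nabla u)[\nabla\chi_j]\to0$.
\end{lemma}

\begin{proof}
Let $u,u'$ be solutions and $\eps\in[0,1)$. For $0<y<1-\eps$ put $w=u(t,y+\eps)-u'(t,y)$, and let $\Delta s,\Delta r,\Delta M,\Delta P$ be the corresponding differences. Put $\fe=\Delta M\Delta s-\Delta P\Delta r$. Integrating $D^2\sigma$ along a segment and using \eqref{abounds} gives
\begin{equation}\label{coerc}
\fe\ge\kappa(\Delta s)^2,\qquad\fe\ge\kappa(\Delta M)^2.
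\end{equation}
Let $\Gamma\in C^1$ be non-decreasing with $\Gamma$ and $\Gamma'$ bounded. If $\eps>0$, suppose also that $\Gamma\le0$. We claim that
\begin{equation}\label{comp}
J(t)=\int\Delta M\,\Gamma(w)\dd y\quad\text{satisfies}\quad J'(t)\ge\int\Gamma'(w)\fe\dd y.
\end{equation}
By (S1), $J$ is locally absolutely continuous and $J'=\int(\Delta M\,\Gamma'(w)\Delta s+\Gamma(w)\partial_y\Delta P)\dd y$. Integrate the second term by parts. The boundary terms are non-negative, since the pressures are non-negative and vanish at $0$ and $1$. By the chain rule for functions of bounded variation \cite[Theorem 3.96]{AFP}, $\partial_y\Gamma(w)$ is the sum of $\Gamma'(w)\Delta r\dd y$ and a non-negative function times the singular part of $\partial_yw$. By (S2), the integral of $-\Delta P$ against the latter is non-negative. This proves \eqref{comp}.

\emph{Uniqueness.} Take $\eps=0$ and $\Gamma=\arctan$. Then $J$ is non-decreasing and $|J|\le\|\Delta M\|_2\|w\|_2$. Since $\Delta M$ and $\Delta s$ are square integrable up to $t=0$ and $w(0,\cdot)=0$, we have $t^{-1}\int_0^t|J|\to0$. So $J(0+)=0$, and likewise $J(T-)=0$ if $T<\infty$. If $T=\infty$, test \eqref{comp} with the square of a cut-off $\zeta(t)$, for functions $\Gamma$ approaching the identity. With \eqref{coerc} this gives $\int\zeta^2\|\Delta M\|_2^2\le C\int\zeta'^2\|w\|_2^2$. By (S3) the average of $\|\Delta M\|_2^2$ over $[t,2t]$ tends to zero, so $J(\infty)=0$ for $\Gamma=\arctan$. In both cases $\fe=0$. Thus $\Delta s=0$ and $u=u'$.

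\emph{The lower bound.} From now on $u'=u$ and $\eps>0$. Choose $t_1<t_2$ on either side of $I$ such that $P(t_1,\cdot)$ and $P(t_2,\cdot)$ are bounded. Since $rP\to1$ as $r\to0$, we have $r\ge c$ and hence $w\ge c\eps$ at these two times. Take $\Gamma$ equal to zero on $[c\eps,\infty)$, with $\Gamma'>0$ elsewhere. Then $J(t_1)=J(t_2)=0$, so $\Gamma'(w)\Delta s=0$ between these times. Thus $\Gamma(w)=0$, that is, $w\ge c\eps$. Let $\eps\to0$.

\emph{The cut-offs.} Take $\Gamma(w)=-1/w$ for $w\ge c\eps$. Testing \eqref{comp} with $\zeta(t)^2$ and using \eqref{coerc} gives
\begin{equation}\label{log}
\int_I\int_0^{1-\eps}\frac{\fe}{w^2}\dd y\dd t\le C,
\end{equation}
uniformly in $\eps$. Let $\chi_j=\chi(j^{-1}\log r)$, where $\chi$ decreases smoothly from one on $(-\infty,1]$ to zero on $[2,\infty)$. By Proposition \ref{tension}, $\chi_j$ vanishes on some set $\{P<c_j\}$. Since $\partial_t\log(w/\eps)=\Delta s/w$ is bounded in $L^2$ and $w/\eps\to r$ almost everywhere, we have $\|\partial_t\chi_j\|_2\le C/j$.

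By Fatou's lemma, for almost every $t$ the inner integral in \eqref{log} is bounded along some sequence $\eps\to0$. On a compact subinterval of $\{P(t,\cdot)>0\}$, the function $u(t,\cdot)$ is absolutely continuous and $r\le1/P$ is bounded. So there $w\le C\eps$ and $\fe\ge c((\Delta s)^2+(\Delta r)^2)$, and hence $\nabla u(t,\cdot)$ is $H^1$ on this subinterval. A second use of Fatou's lemma gives
\[
\int_{\Omega_I}r^{-2}a(\nabla u)[(\partial_ys,\partial_yr)]\le C.
\]
By \eqref{abounds}, $a[(0,q_2)]\le2a[q]+2a[(q_1,0)]\le Ca[q]$. Therefore $\int a[(0,\partial_y\chi_j)]\le C/j^2$. Finally, $\chi_j(t,\cdot)$ vanishes near the zeros of $P(t,\cdot)$, so it is absolutely continuous on $(0,1)$, and $\partial_y\chi_j\in L^2$ by the lower bound in \eqref{abounds}.
\end{proof}

\subsection{Compactness}

Let $\phi_{(k,i)}=Z_i(k)$. A bridge is a system of type (a). By Lemma \ref{horizon} we may replace the Doob transform by such a system with a distant free end. To $z=(t,y)\in\Omega$ we attach the site $x=x(z)=(\lfloor dt\rfloor,\lceil dy\rceil)$, so that quantities indexed by sites become functions on $\Omega$. Convergence in probability and uniform integrability refer to $\P\otimes\mathrm dz$ on $\Omega_I$.

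\begin{lemma}\label{compact}
Every sequence $d\to\infty$ has a subsequence along which, for some profile $u$ satisfying (S3) and for every $I$,
\begin{enumerate}[(i)]
\item $\phi_x/d\to u(t,\cdot)$ in $L^2(\P\otimes\mathrm dy)$, uniformly for $t\in I$;
\item $\E\eta_x\to s$ in $L^2(\Omega_I)$, and $\eta_x^2$ is uniformly integrable;
\item $\E V'(\eta_x)$ converges weakly in $L^2(\Omega_I)$ to some $\bar M$ with $\partial_t\bar M\in L^2(\Omega_I)$;
\item $\int_{\Omega_I}P_x\dd z$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a bridge of length $n$. Let $\phi^0$ be the linear interpolation of its endpoints and $w=\phi-\phi^0$. On the face $\{g_x=0\}$ we have $w_x\ge w_{x+e_2}$. So for increasing $\Gamma$ with $\Gamma(0)=0$ the field $\Gamma(w_x)$ points outwards, and the divergence theorem gives $\sum\E[V'(\eta_x)\nabla\Gamma(w)_x]\le\sum\E\Gamma'(w_x)$. We may subtract $V'(\nabla\phi^0_x)$ from $V'(\eta_x)$, as it is constant along rows. Hence
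\[
\kappa\sum_x\E[\nabla w_x\nabla\Gamma(w)_x]\le\sum_x\E\Gamma'(w_x).
\]
Take $\Gamma(w)=w$, and then $\Gamma(w)=w^3$, for which $\nabla w\,\nabla(w^3)\ge\frac34(\nabla(w|w|))^2$. Summing along rows, we obtain
\begin{equation}\label{apriori}
\sum_x\E(\nabla w_x)^2\le Cnd,\qquad\max_k\sum_i\E w_{(k,i)}^4\le Cn^4d.
\end{equation}

Let $u_d=\E\phi_x/d$, interpolated linearly in $t$. For bridges, \eqref{apriori} shows that $u_d$ is bounded in $H^1((0,T);L^2)$ and that the functions $u_d(t,\cdot)^2$ are uniformly integrable. For the Doob transform, condition on the heights at time $n=\lfloor T'd\rfloor$. By Lemma \ref{growth}, $\limsup_dd^{-3}\E|Z(n)|^2=o(T'^2)$. This gives the $H^1$ bound on finite intervals. It also shows that the contribution of $Z(n)$ to $\phi^0/d$ at a fixed time $t$ is small in $L^2$ when $T'$ is large, which gives uniform integrability. By the theorems of Helly and Arzel\`a--Ascoli, a subsequence of $u_d$ converges in $L^2(0,1)$, locally uniformly in $t$, to a profile satisfying (S3). Part (i) follows since $\Var\phi_x\le Cd$.

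Next apply Lemma \ref{coupling} to $\phi$ and its shift by $j\le cd$ time steps, with $\Gamma(w)=w$ and with $\zeta$ the square of a cut-off in $k/d$. Under any coupling, $\sum\E w_x^2\le C(j^2d^2+d^3)$ over the support of $\zeta$. By the Cauchy--Schwarz inequality,
\[
\int_{\Omega_I}\E(\eta_{x+je_1}-\eta'_x)^2\dd z\le Cd^{-4}\sum_x\E w_x^2\le C\big((j/d)^2+1/d\big),
\]
where $\phi'$ is the coupled copy. The same bound holds for the time shifts of $\E\eta_x$ and $\E V'(\eta_x)$, which gives (iii). It also shows that $\E\eta_x$ is close in $L^2$ to its average over a short macroscopic time interval. That average is a difference quotient of $u_d$, so it converges strongly. This gives (ii), since $\eta_x-\E\eta_x$ has bounded fourth moment. For (iv), multiply \eqref{balance} by a cut-off in $k/d$, and sum over all times and over the labels up to $i$.
\end{proof}

\subsection{Proof of Theorem \ref{shape}}

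By Lemma \ref{pde} it is enough to show that the profile in Lemma \ref{compact} is a solution. We first record three tools, which are used again in Section \ref{sec:fluct}.

\emph{Localisation.} Suppose that countably many sequences of functions on $\Omega$ converge weakly, in $L^1_{\rm loc}$ or as non-negative measures. By the Lebesgue differentiation theorem, for almost every $z$ there are squares $R$ centred at $x(z)$, with $\ell/d\to0$ sufficiently slowly, such that the averages over $R$ and $R'$ converge to the densities of the limits at $z$. By Lemma \ref{compact}(ii) we may also assume that $\av_R|\E\eta_x-s(z)|^2\to0$, so that $\eta_x^2$ is uniformly integrable on $R$.

\emph{An exact identity.} Let $\Psi(t,\xi)=\zeta(t)f(\xi)$, where $\zeta\in C_c^\infty(0,T)$ and $f'\in C_c^\infty(\R)$. Let $v\equiv1$, or let $v$ be tangent with $\sup|v_x|$ and $Q(v)$ bounded in $d$. The field $\Psi(k/d,\phi_x/d)v_x$ is tangent, so its image under $\delta$ has mean zero. Divide this identity by $d$ and expand $\Psi$ to first order. By Lemma \ref{compact}(i) and (ii),
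\begin{equation}\label{loop}
\int_\Omega\E\Big[\Psi\,d\big(\partial_xv_x-V'(\eta_x)\nabla v_x\big)+v_x\big(\Psi_\xi(1-V'(\eta_x)\eta_x)-\Psi_tV'(\eta_x)\big)\Big]\dd z\to0,
\end{equation}
where $\Psi$ and its partial derivatives are evaluated at $(t,u(z))$.

\emph{A change of variable.} Let $u$ be non-decreasing on $(0,1)$ and $Y(\xi)=|\{y:u(y)\le\xi\}|$. Suppose that $A_1,A_2\in L^1(0,1)$ satisfy $\int(A_1f'(u)+A_2f(u))\dd y=0$ for all $f$ as above, and let $\Phi(y)=\int_0^yA_2$. Then $\Phi(1)=0$, and Fubini's theorem gives $\int A_2f(u)\dd y=-\int f'(\xi)\Phi(Y(\xi))\dd\xi$. So the image of $A_1\dd y$ under $u$ is $\Phi(Y(\xi))\dd\xi$. If $u$ is strictly increasing, taking the image under $Y$ gives
\begin{equation}\label{oned}
A_1(y)\dd y=\Phi(y)\,u(\mathrm dy).
\end{equation}

Now pass to a subsequence along which $\gamma_x$ converges weakly to some $\gamma$, and along which $P_x\dd z$ and $\E[A\circ\theta_x]$ converge weakly, for $A$ in a countable dense set of test functions. The measures $\E g_x\dd z$ converge to $\partial_yu$. The function $u$ has locally bounded variation, so at almost every $z$ it is differentiable in the $L^1$ sense with gradient $\nabla u(z)$ \cite[Theorem 3.83]{AFP}. Localise at such a point. If $r(z)>0$, Lemma \ref{rigid} applies with $p=\nabla u(z)$, and \eqref{MP} gives $\bar M=M(\nabla u)$ and $\gamma=rP(\nabla u)$ at $z$. If $r(z)=0$, then $\gamma(z)=1$ by \eqref{smallgap}. In either case $\gamma(z)>0$.

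Take $v\equiv1$ in \eqref{loop}. As $\E[1-V'(\eta_x)\eta_x]$ converges weakly to $\gamma-\bar Ms$, we obtain
\[
0=\int_\Omega\big(\gamma\Psi_\xi-\bar M(\Psi_t+s\Psi_\xi)\big)=\int_\Omega\big(\gamma\Psi_\xi+\Psi\,\partial_t\bar M\big).
\]
For almost every $t$, the change of variable applies with $A_1=\gamma$ and $A_2=\partial_t\bar M$. The image of $\gamma\dd y$ has no atoms, so $u(t,\cdot)$ is strictly increasing and \eqref{oned} holds. Its absolutely continuous part reads $\gamma=\Phi r$. Hence $r>0$ almost everywhere and $P(\nabla u)=\Phi=\int_0^y\partial_t\bar M$, which is (S1). Its singular part is (S2). \qed

\medskip
The proof has also identified the local statistics. Under $\P\otimes\mathrm dz$ on $\Omega_I$,
\begin{equation}\label{local}
\text{the law of }(z,\theta_{x(z)}\phi)\text{ converges to }\mathrm dz\,\mu_{\nabla u(z)}.
\end{equation}

\section{Fluctuations}\label{sec:fluct}

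Until the end of the section $F=F_d$ and $\Lambda$ are as in Theorem \ref{gff}(i). By \eqref{BL}, $\Var F$ is bounded. Also $|\Lambda(\psi)|\le C\|\partial_t\psi\|_2$, so $\cV<\infty$.

\subsection{An upper bound for the variance}

\begin{lemma}\label{upper}
$\limsup_d\Var F\le\cV$.
\end{lemma}

\begin{proof}
The maximiser $v^*$ in \eqref{varf} has $Q(v^*)=\Var F\le C$. Summing along rows gives $d^{-1}\sum_i\E(v^*_{(k,i)})^2\le Ck/d$. Since truncation decreases $Q$, the field $v=[v^*]_K$ satisfies
\begin{equation}\label{trunc}
\Var F\le2\E\langle DF,v\rangle-Q(v)+C/K.
\end{equation}
Pass to a subsequence along which $\Var F$ tends to its upper limit and the following limits exist. The functions $\E v_x$ converge weakly to $\psi$, and $d\,\E\nabla v_x$ converges weakly in $L^2(\Omega)$ to $q_1=\partial_t\psi$. Here $|\psi|\le K$, and $\psi$ vanishes at $t=0$, and at $t=T$ if $T<\infty$. It follows that $\E\langle DF,v\rangle\to\Lambda(\psi)$. The functions $d\,\E[\partial_xv_x-V'(\eta_x)\nabla v_x]$ are uniformly integrable on each $\Omega_I$, and we define $q_2$ by writing their weak limit as $Pq_2-Mq_1$. Finally the measures $d^2Q_x(v)\dd z$, whose mass is $Q(v)$, converge.

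Localise and apply Lemma \ref{energy} to the field $d\cdot v$. By \eqref{alim}, $a(\nabla u)[q]$ is at most the density of the last limit, almost everywhere. Hence
\begin{equation}\label{liminf}
\lim\Var F\le2\Lambda(\psi)-\int_\Omega a(\nabla u)[q]+C/K.
\end{equation}

We next show that $q_2$ is the derivative of $\psi$ in $y$, by passing to the limit in \eqref{loop}. Let $A$ be $V'(\eta_0)$ or $V'(\eta_0)\eta_0$. The coefficient of $A\circ\theta_x$ in \eqref{loop} is bounded, and changes by $o(1)$ in probability when $x$ is shifted by $e_1$. By uniform integrability we may replace $A$ by $j^{-1}\sum_{l<j}A\circ\theta_{le_1}$. By \eqref{local} and ergodicity under $\theta_{e_1}$, this average may in turn be replaced by $\mu_{\nabla u(z)}[A]$, with an error in $L^1$ which vanishes as $d\to\infty$ and then $j\to\infty$. We obtain
\[
0=\int_\Omega\Big(\Psi(Pq_2-M\partial_t\psi)+\psi\big(rP\Psi_\xi-M(\Psi_t+s\Psi_\xi)\big)\Big)
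=\int_\Omega\big(\Psi(Pq_2+\psi\,\partial_yP)+\psi rP\Psi_\xi\big),
\]
where the second equality uses $\partial_tM=\partial_yP$. By \eqref{oned}, for almost every $t$,
\[
P\psi=\int_0^y(Pq_2+\psi\,\partial_yP).
\]
So $\psi(t,\cdot)$ is locally absolutely continuous on $\{P(t,\cdot)>0\}$, with derivative $q_2$.

It remains to approximate $\psi$ by functions in $\cC$, in the norm $(\int a(\nabla u)[\,\cdot\,])^{1/2}$ for the gradient. The functional $\Lambda$ is continuous in this norm. First multiply $\psi$ by cut-offs $\zeta(t)$ with compact support in $(0,T)$ which increase to one. The additional term $\int\zeta'^2\psi^2$ can be made small by Hardy's inequality at a finite endpoint, and by the boundedness of $\psi$ at infinity. Next multiply by $\chi_j$ from Lemma \ref{pde}. The error tends to zero because $\psi$ is bounded. The product lies in $H^1(\Omega_I)$, by \eqref{abounds} and because $\chi_j=0$ on $\{P<c_j\}$. Finally approximate it in $H^1$ by functions in $\cC$. This is enough, since $a(\nabla u)$ is bounded on $\Omega_I$. Thus the right-hand side of \eqref{liminf} is at most $\cV+C/K$. Let $K\to\infty$.
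\end{proof}

\subsection{An approximate integration by parts}

\begin{lemma}\label{score}
Let $\psi\in\cC$ and $\eps>0$. There are random variables $\tilde S_d$ with $\limsup\E\tilde S_d^2\le\cE(\psi)+\eps$, and uniformly bounded random variables $\Lambda_d$ converging in probability to a constant within $\eps$ of $\Lambda(\psi)$, such that
\[
\E[\tilde S_d\Phi(F)]=\E[\Lambda_d\Phi'(F)]
\]
for every $\Phi\in C^1$ with bounded derivative.
\end{lemma}

\begin{proof}
We first replace $\psi$ by a smooth function of time and position. Let $I$ contain the time support of $\psi$ in its interior, and let $Y(t,\xi)=|\{y:u(t,y)\le\xi\}|$. For $t\in I$ the density $\rho=\partial_\xi Y$ is bounded, and $\rho(t,u)=1/r$ almost everywhere. Differentiating $\int f(u(t,y))\dd y$ in $t$ gives $\partial_tY=-\rho\,s(t,Y)\in L^2(I\times\R)$.

Let $\Psi$ be a mollification of $\psi(t,Y(t,\xi))$. It is bounded, and so are its derivatives. The image of $\mathrm dz$ under $z\mapsto(t,u(z))$ has bounded density. So, as the mollification is removed, $\Psi_\xi(t,u)\to r^{-1}\partial_y\psi$ boundedly almost everywhere, and $\Psi_t(t,u)\to\partial_t\psi-sr^{-1}\partial_y\psi$ in $L^2$. By \eqref{abounds},
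\[
q=(\Psi_t+s\Psi_\xi,\ r\Psi_\xi)\quad\text{satisfies}\quad\int_\Omega a(\nabla u)[q-\nabla\psi]\to0.
\]
Fix $\Psi$ such that $\int a(\nabla u)[q]\le\cE(\psi)+\eps/2$ and $\Lambda(\Psi(t,u))$ is within $\eps$ of $\Lambda(\psi)$.

Let $v_x=\Psi(k/d,\phi_x/d)$ and $\Lambda_d=\langle DF,v\rangle$. Then $\Lambda_d\to\Lambda(\Psi(t,u))$ by Theorem \ref{shape}. The parameters which correspond to $q$ are $\alpha=\Psi_t$ and $\beta=\Psi_\xi$. By \eqref{local} and uniform integrability, $Q(v)$ converges to the integral over $\Omega$ of the first term in \eqref{aell}.

Let $B=\{1,\ldots,\ell-1\}^2$. For $x_0\in\{0,\ldots,\ell-1\}^2$, consider the boxes $B+x$ with $x\in x_0+\ell\Z^2$ which lie in the interior of the system and avoid the times $\lfloor dt_j\rfloor$. Let $\tilde S_d$ be the conditional expectation of $\delta v$ given all heights outside these boxes. Since $F$ is a function of those heights, the required identity follows from Lemma \ref{HS}. The boxes are conditionally independent and each term of $\delta v$ involves at most one of them. Hence
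\[
\E\tilde S_d^2\le Q(v)-\sum_x\E\Var(\delta v\mid\phi\text{ off }B+x).
\]
Choose $x_0$ so that the last sum is at least its average over $x_0$. The terms of $d\,\delta v$ which involve $B+x$ differ from $S^q_B\circ\theta_x$ by a constant and an error. This error tends to zero when $\phi_x/d\to u(z)$, locally uniformly in the height differences. The conditional variance is continuous in the boundary data, so \eqref{local} and Fatou's lemma give
\[
\limsup_d\E\tilde S_d^2\le\int_\Omega a_\ell(\nabla u)[q].
\]
The integrand is at most $C(1+s^2)1_{\Omega_I}$. By \eqref{alim}, a large $\ell$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{gff}}

Consider case (i) and put $\bar F=F-\E F$. Choose $\psi\in\cC$ with $2\Lambda(\psi)-\cE(\psi)\ge\cV-\eps$. By Lemma \ref{score}, $\E[\tilde S_d\bar F]=\E\Lambda_d$, and so
\[
0\le\E(\bar F-\tilde S_d)^2\le\Var F-\cV+4\eps+o(1).
\]
With Lemma \ref{upper} this shows that $\Var F\to\cV$. It also shows that $\limsup\E(\bar F-\tilde S_d)^2\le4\eps$, and therefore that the limit of $\Lambda_d$ is $\cV+O(\sqrt\eps)$. Applying Lemma \ref{score} to an exponential gives, locally uniformly in $\lambda\in\R$,
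\[
\E[\bar Fe^{\mathrm i\lambda\bar F}]=\mathrm i\lambda\cV\,\E e^{\mathrm i\lambda\bar F}+O(\sqrt\eps)+o(1).
\]
As $\eps$ is arbitrary, the characteristic function $\varphi_d$ of $\bar F$ satisfies $\varphi_d'(\lambda)=-\lambda\cV\varphi_d(\lambda)+o(1)$. Hence $\varphi_d(\lambda)\to e^{-\lambda^2\cV/2}$.

In case (ii), choose continuous $\tilde f_j$ within $\eps$ of $f_j'(u(t_j,\cdot))$ in $L^2(0,1)$. Let $\tilde F_d$, $\tilde\Lambda$ and $\tilde\cV$ be the corresponding quantities in case (i). By \eqref{BL} and Theorem \ref{shape},
\[
\Var(F_d-\tilde F_d)\le\frac Cd\sum_{j,i}\E\big(f_j'(Z_i(\lfloor dt_j\rfloor)/d)-\tilde f_j(i/d)\big)^2\le C\eps^2+o(1).
\]
The number $\cV^{1/2}$ is the norm of $\Lambda$ dual to $\cE^{1/2}$, so $|\cV^{1/2}-\tilde\cV^{1/2}|\le C\eps$. Letting $\eps\to0$ completes the proof. \qed

\appendix

\section{The Doob $h$-transform}\label{app}

We use the following result \cite[Theorem 1 and Proposition 4]{DW}. Let $d\ge3$ and suppose that the increments are centred and have all moments. Then there is a strictly positive function $h$ of polynomial growth on the interior of $W^d$ such that $\E_x[h(S(1));\tau>1]=h(x)$ and, for a constant $c_d>0$,
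\[
\P_x(\tau>n)\sim c_dh(x)n^{-d(d-1)/4},\qquad n\to\infty.
\]
The harmonicity equation defines $h$ on the boundary of $W^d$. If $G_n(x,x')$ is the transition density of the killed walk, then that of $Z$ is $G_n(x,x')h(x')/h(x)$.

\begin{lemma}\label{horizon}
Fix $d$ and $n$. As $n'\to\infty$, the density of $(S(1),\ldots,S(n))$ given $\tau>n'$ converges to that of $(Z(1),\ldots,Z(n))$, in $L^1$ with any polynomial weight.
\end{lemma}

\begin{proof}
On ordered paths the conditional density is proportional to $e^{-H}(n')^{d(d-1)/4}\P_{S(n)}(\tau>n'-n)$. This function is log-concave by Pr\'ekopa's theorem, and converges in the interior to $c_de^{-H}h(S(n))$. The limit is positive and integrable, so by log-concavity the sequence is eventually bounded by $Ce^{-c|\phi|}$. Dominated convergence applies.
\end{proof}

In Sections \ref{sec:shape} and \ref{sec:fluct} we take $n=d^2$, and $n'=n'(d)$ so large that the resulting errors in laws, means and second moments tend to zero.

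\begin{lemma}\label{growth}
For every large integer $K$, all $d\ge K$ and all $n\ge3Kd$,
\[
\E|Z(n)-x^0|^2\le CK^{-2}n^2d+C_Knd^2.
\]
\end{lemma}

\begin{proof}
Every exponential tilt of $e^{-V}$ satisfies \eqref{ass}. Its variance therefore lies in $[\kappa,1/\kappa]$, and its density and centred fourth moment are bounded uniformly in the tilt. It follows that the Cram\'er rate function is comparable to the square of its argument, and that the tilt with mean $b$ has parameter at most $|b|/\kappa$. Ignoring the ordering and tilting each component gives
\begin{equation}\label{Gup}
G_n(x,x')\le C^de^{-c|x'-x|^2/n}.
\end{equation}

For a lower bound let $b_i=(x_i'-x_i)/n$ and $\vartheta(k)=\min(k/d,(n-k)/d,K)$. The walks are ordered if, for $0<k<n$, walk $i$ stays in the tube of width $\vartheta(k)$ centred at $x_i+kb_i+i\vartheta(k)$. During the first and last $Kd$ steps, confine it to the middle half of its tube. These steps have size at most $|b_i|+K+1$, and the product of the widths is at least $e^{-C_Kd}$. They therefore contribute at least $\exp(-Cnb_i^2-C_Kd)$.

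In between, tilt the increments to have mean $b_i$. Inside the tube this costs a factor of at most $\exp(Cnb_i^2+CK|b_i|)$. Split the time into blocks with lengths between $K^2$ and $2K^2$. By the invariance principle, which is uniform in the tilt, a walk started in the middle half stays in the tube during a block and ends in the middle half with probability at least $c$. Altogether
\begin{equation}\label{Glow}
G_n(x,x')\ge\exp\big(-C|x'-x|^2/n-CndK^{-2}-C_Kd^2\big).
\end{equation}

Use \eqref{Gup} at time $n$ and \eqref{Glow} at time $jn$, for a large fixed integer $j$. This gives
\[
G_n(x,x')e^{c|x'-x|^2/(2n)}\le G_{jn}(x,x')\exp(CndK^{-2}+C_Kd^2).
\]
Multiply by $h(x')/h(x)$ and integrate in $x'$. By harmonicity,
\[
\E e^{c|Z(n)-x^0|^2/(2n)}\le\exp(CndK^{-2}+C_Kd^2),
\]
and Jensen's inequality gives the result.
\end{proof}

\end{document}
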